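\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{rema}[prop]{Remark}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Curvature measures with continuous density]{Hypersurfaces of Prescribed Curvature Measure with Continuous Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guan, Li and Li solved the problem of prescribing a curvature measure of a star-shaped hypersurface for positive densities of class $C^2$. We solve it for every positive continuous density. The solution is unique, it belongs to $W^{2,p}$ for all $p<\infty$, and it is of class $C^{2,\alpha}$ exactly when the density is of class $C^\alpha$. The proof rests on first and second order a priori estimates which involve no derivative of the density.
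\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is existence and optimal regularity in the problem of prescribing curvature measures. These measures are the coefficients in the local Steiner formula of convex geometry \cite{sch}, and prescribing one of them is the analogue of the Christoffel--Minkowski problem for area measures.

Let $M=\{\rho(x)x:x\in\Sn\}$ be a star-shaped hypersurface in $\R^{n+1}$, with principal curvatures $\kappa=(\kappa_1,\dots,\kappa_n)$ and area element $d\mu$. Up to a constant factor, its $(n-k)$-th curvature measure is
\[
\mathcal C_{n-k}(M,E)=\int_{\{\rho(x)x:\,x\in E\}}\sigma_k(\kappa)\,d\mu,\qquad E\subset\Sn\ \text{Borel},
\]
where $\sigma_k$ is the $k$-th elementary symmetric function. The problem is the following.

\medskip
\noindent{\bf Q:} {\it Given a positive function $f$ on $\Sn$, is there a star-shaped $M$ with $\mathcal C_{n-k}(M,\cdot)=f\,dx$, and how regular is it?}
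\medskip

In terms of $\rho$, and with $D$ the connection of the round metric, one has to solve
\begin{equation}\label{eq}
\sigma_k(\kappa)=\frac{f}{\rho^{n-1}\sqrt{\rho^2+|D\rho|^2}}\qquad\text{on }\Sn .
\end{equation}
Let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. By an \emph{admissible solution} we mean a positive function $\rho$, in $W^{2,p}(\Sn)$ for some $p>n$, such that $\kappa\in\Gamma_k$ and \eqref{eq} hold almost everywhere.

The case $k=n$ is Alexandrov's problem \cite{A}. For $k<n$, Guan--Lin--Ma \cite{GLM} found convex solutions under a convexity condition on $f$, and Guan--Li--Li proved the following two theorems.

\medskip
\noindent{\bf Theorem A.} {\it (\cite[Theorem 1.1]{GLL}) If $1\le k\le n-1$ and $0<f\in C^2(\Sn)$, then \eqref{eq} has a unique classical admissible solution. For $0<\alpha<1$, its $C^{3,\alpha}$ norm is bounded in terms of $n$, $k$, $\alpha$, $\min f$ and $\|f\|_{C^{1,1}}$.}

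\medskip
\noindent{\bf Theorem B.} {\it (\cite[Theorem 1.2]{GLL}) If moreover
\begin{equation}\label{convex}
|X|^{\frac{n+1}k}f\big(X/|X|\big)^{-\frac1k}\ \text{ is convex in }\R^{n+1}\setminus\{0\},
\end{equation}
then this solution is strictly convex.}
\medskip

Theorem A was extended to other powers of the support function in \cite{H}, and to hyperbolic space in \cite{Y1}. Curvature estimates for admissible solutions of the general equation $\sigma_k(\kappa)=f(X,\nu)$ were obtained for $k=2$ by Guan--Ren--Wang \cite{GRW} and, after work of Ren--Wang, for $k\ge n/2$ by Yan \cite{Yan}; see also Yang \cite{Y2}. These results use two derivatives of the data. For $k=2$ there are interior estimates with Lipschitz data for convex and semi-convex graphs \cite{CJZ,Lia}. For convex hypersurfaces with prescribed curvature measure, $C^{1,\alpha}$ regularity is studied in \cite{CWW}.

Since \eqref{eq} is of second order, one expects much more. For the Monge--Amp\`ere equation, Caffarelli \cite{C} showed that strictly convex solutions are $W^{2,p}$ when the density is positive and continuous, and $C^{2,\alpha}$ when it is also $C^\alpha$. The corresponding theory for the Hessian equation $\sigma_k(D^2u)=f$ is very recent. We refer to Lyu \cite{Ly1,Ly2}, to Jin--Liu--Zhang \cite{JLZ}, and to the work of Chen--Zhou--Zhu on $k=2$ described in those papers. These results do not apply to \eqref{eq}, where the operator and the admissible cone both depend on the gradient. To our knowledge, neither a gradient estimate nor a second order estimate was available for admissible solutions of \eqref{eq} with $1<k<n$ and $f$ merely H\"older continuous. Our main result is as follows.

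\begin{theo}\label{main}
Let $n\ge2$, $1\le k\le n-1$, and let $f$ be a positive continuous function on $\Sn$.
\begin{enumerate}
\item[(i)] Equation \eqref{eq} has exactly one admissible solution $\rho$. For every $p<\infty$,
\[
\|\log\rho\|_{W^{2,p}(\Sn)}\le C,
\]
where $C$ depends only on $n$, $k$, $p$, $\min f$, $\max f$ and the modulus of continuity of $f$.
\item[(ii)] Let $0<\alpha<1$. Then $\rho\in C^{2,\alpha}(\Sn)$ if and only if $f\in C^\alpha(\Sn)$. In that case
\[
\|\log\rho\|_{C^{2,\alpha}(\Sn)}\le C\big(n,k,\alpha,\min f,\|f\|_{C^\alpha}\big).
\]
\end{enumerate}
\end{theo}

Thus $\mathcal C_{n-k}$ is a bijection from the $k$-convex radial graphs of class $C^{2,\alpha}$ onto the measures with positive $C^\alpha$ density. Part (i) is false for $p=\infty$; see Remark \ref{sharp}. As a consequence of Theorem \ref{main}, convex solutions exist without any smoothness hypothesis on $f$.

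\begin{theo}\label{cvx}
Let $1\le k\le n-1$, and let $f$ be a positive function satisfying \eqref{convex}. Then the admissible solution of \eqref{eq} bounds a convex body and is of class $C^{2,\alpha}$ for all $\alpha\in(0,1)$.
\end{theo}

We briefly describe the proof and its debts. For the gradient estimate, we compare $M$ with a $k$-convex envelope which is star-shaped with respect to a small ball. Two integral inequalities show that the support function is almost constant on the set where $M$ differs from the envelope. This gives $D\rho\in L^p$, and the doubling of variables of Ishii--Lions \cite{IL} then gives a Lipschitz bound. The envelope is built by Berman's penalization \cite{B}, and its use is suggested by the orthogonality relation of Berman--Boucksom \cite{BB}.

For the second order estimates, we smooth $M$ by a flow whose speed is a strongly convex function of $H/u$, the mean curvature divided by the support function. The quantity $H/u$ and the use of the concavity of $\sigma_k/\sigma_1$ to the power $1/(k-1)$ come from \cite{GLL}. We show that the density of the curvature measure almost increases along the flow, by an amount which controls the oscillation of $H/u$. For Hessian equations, comparison of a solution with linear averages of itself is used in \cite{JLZ,Ly2}. An auxiliary flow is used for the complex Monge--Amp\`ere equation in \cite{LWZ}. As in \cite{C,Ly2}, the $W^{2,p}$ bound is derived from the decay of level sets.

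Section 2 contains notation, the basic differential inequality and some standard results. The gradient estimate is proved in Section 3. In Section 4 we prove the second order estimates and then Theorems \ref{main} and \ref{cvx}.

\section{Preliminaries}

We regard $\sigma_k$ and $\Gamma_k$ also as defined on symmetric matrices, and use the following facts \cite{CNS,HS}. The set $\Gamma_k$ is a convex cone, it is a component of $\{\sigma_k>0\}$, and it is stable under addition of nonnegative matrices. On $\Gamma_k$ the function $\sigma_k^{1/k}$ is increasing and concave, and
\begin{equation}\label{mac}
\sigma_1\ge c\,\sigma_k^{1/k},\qquad \sigma_{k-1}\ge c\,\sigma_k^{(k-1)/k},\qquad \sigma_{k+1}\le C\sigma_k^{(k+1)/k}.
\end{equation}
If $k\ge2$, then $|A|\le\sigma_1(A)$ on $\Gamma_k$, and $(\sigma_k/\sigma_1)^{1/(k-1)}$ is increasing and concave there. Hence so is $\log(\sigma_k/\sigma_1)$.

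For a function $v=\log\rho$ on $\Sn$, let $\Omega_v=\{rx:0\le r\le e^{v(x)}\}$ and $M=\partial\Omega_v$. We write $X$ for the position vector, $\nu$ for the outer normal, $u=u[v]=\<X,\nu\>$ for the support function, $A=(h_{ij})$ for the second fundamental form, and $H=\sigma_1(\kappa)$. The symbols $\nabla$, $\Delta$, $\dv_g$ refer to the induced metric $g$. The symbols $D$, $\dv$, $dx$, $|E|$, $d(x,y)$, $B_r(x)$ refer to the round metric. Functions on $M$ and on $\Sn$ are identified by radial projection. With $W=\sqrt{1+|Dv|^2}$, in an orthonormal frame on $\Sn$,
\begin{equation}\label{graph}
\begin{gathered}
g_{ij}=\rho^2(\delta_{ij}+D_ivD_jv),\qquad h_{ij}=u(\delta_{ij}+D_ivD_jv-D_{ij}v),\\
\nu=\frac{x-Dv}W,\qquad u=\frac\rho W,\qquad d\mu=\rho^nW\,dx,\qquad \<X,\nabla\xi\>=\frac{Dv\cdot D\xi}{W^2}.
\end{gathered}
\end{equation}
The principal curvatures are the eigenvalues of $S[v]/(\rho W)$, where
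\[
S[v]=I-J\,D^2v\,J,\qquad J=(I+Dv\otimes Dv)^{-1/2}.
\]
We call $v$ admissible if $S[v]\in\Gamma_k$. Equation \eqref{eq} reads
\begin{equation}\label{K}
\cK[v]:=e^{(n-k)v}W^{1-k}\sigma_k(S[v])=\rho^{n+1}\frac{\sigma_k(\kappa)}u=f .
\end{equation}
Every admissible $v$ satisfies
\begin{equation}\label{meanconvex}
\dv(Dv/W)=n/W-\rho H\le n .
\end{equation}

Now let $v$ be smooth and admissible. In an orthonormal frame on $M$, put
\[
w=\frac Hu,\quad \vp=\log\frac{\sigma_k(\kappa)}u,\quad a=\nabla\log w,\quad b=\nabla\log u,\quad F^{ij}=\frac{\partial\log\sigma_k}{\partial h_{ij}}.
\]
Then $F^{ij}h_{ij}=k$, and the Newton tensor $\sigma_kF^{ij}$ is positive and divergence free \cite{R}. We have the standard identities
\begin{equation}\label{ids}
\begin{gathered}
\nabla_iu=h_{ij}\<X,e_j\>,\qquad \nabla_{ij}u=\<X,\nabla h_{ij}\>+h_{ij}-u(h^2)_{ij},\\
\Delta h_{ij}=\nabla_{ij}H+H(h^2)_{ij}-|A|^2h_{ij}.
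\end{gathered}
\end{equation}

Consider a variation $\partial_tv=-\psi$. It has inward normal speed $u\psi$ and tangential part $-\psi X^\top$. So a symmetric function $G$ of the curvatures varies by
\[
G^{ij}\big(\nabla_{ij}(u\psi)+u\psi(h^2)_{ij}\big)-\psi\<X,\nabla G\>
=G^{ij}\big(u\nabla_{ij}\psi+2\nabla_iu\nabla_j\psi+\psi h_{ij}\big).
\]
Also $\partial_t\log u=-\psi+\<X,\nabla\psi\>$, by \eqref{graph}. Therefore
\begin{align}
\partial_tw&=\Delta\psi+\<2b-wX,\nabla\psi\>+2\psi w,\label{wt}\\
\partial_t\vp&=\cL\psi+(k+1)\psi,\label{phit}
\end{align}
where $\cL\psi=F^{ij}(u\nabla_{ij}\psi+2\nabla_iu\nabla_j\psi)-\<X,\nabla\psi\>$.

The next computation is made in \cite[Section 3]{GLL} at a maximum point of $w$. We need it at every point.

\begin{prop}\label{basic}
If $k\ge2$ and $v$ is smooth and admissible, then
\[
\cL w\ge\Delta\vp-w\<X,\nabla\vp\>+|a|^2+2\<a,b\>+(k-1)(|A|^2-w).
\]
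\end{prop}

\begin{proof}
Let $Q=-\sum_s(\log\sigma_k)''(\nabla_sA,\nabla_sA)$. The concavity of $\log(\sigma_k/\sigma_1)$ gives $Q\ge|\nabla\log H|^2=|a+b|^2$. By \eqref{ids},
\begin{align*}
F^{ij}\nabla_{ij}H&=\Delta\vp+\Delta\log u+Q-HF^{ij}(h^2)_{ij}+k|A|^2,\\
F^{ij}\nabla_{ij}u&=\<X,\nabla\vp+b\>+k-uF^{ij}(h^2)_{ij},\\
\Delta\log u&=\<X,\nabla w+wb\>+w-|A|^2-|b|^2 .
\end{align*}
Since $H=uw$, we have $\cL w=F^{ij}\nabla_{ij}H-wF^{ij}\nabla_{ij}u-\<X,\nabla w\>$. Hence
\[
\cL w=\Delta\vp-w\<X,\nabla\vp\>+Q-|b|^2+(k-1)(|A|^2-w).\qedhere
\]
\end{proof}

We also need a small variant of Theorem A, which has the same proof.

\begin{lemm}\label{smooth}
Let $1\le k\le n-1$, $m\ge0$ and $0<G\in C^\infty(\Sn)$. The equation $e^{mz}\cK[z]=G$ has a unique smooth admissible solution $z$, which depends smoothly on $G$. Solutions $z_1,z_2$ with data $G_1,G_2$ satisfy
\begin{equation}\label{comp}
(m+n-k)\max(z_1-z_2)\le\max\log(G_1/G_2).
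\end{equation}
In particular,
\begin{equation}\label{c01}
\|z\|_\infty\le\frac{\|\log (G/\binom nk)\|_\infty}{m+n-k},\qquad
\|Dz\|_\infty\le\frac{\|D\log G\|_\infty}{m+n-k}.
\end{equation}
\end{lemm}

\begin{proof}
At a maximum of $z_1-z_2$ the gradients agree and $S[z_1]\ge S[z_2]$. This gives \eqref{comp}. Comparing $z$ with $0$ and with its own rotations gives \eqref{c01}.

The function $\vp$ is the restriction to $M$ of $\log G(X/|X|)-(m+n+1)\log|X|$. Thus $|\nabla\vp|\le C$ and $|\Delta\vp|\le C(1+H)$, with $C$ depending on $G$ and $m$. If $k\ge2$, Proposition \ref{basic} gives $|A|^2\le C(1+H)$ at a maximum of $w$, and so $z$ is bounded in $C^2$. Higher estimates follow from the Evans--Krylov and Schauder theorems, or from quasilinear theory if $k=1$ \cite{GT}. The linearized operator is invertible, by the maximum principle, because $m+n-k>0$. The continuity method, started at $z=0$, completes the proof.
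\end{proof}

Finally we record some linear parabolic estimates. Let $T\le1$, and let
\[
\cP=\partial_t-D_i(\mathsf a^{ij}D_j)-Y^iD_i
\]
have smooth coefficients on $\Sn\times[0,T]$, with $\mathsf a$ symmetric and
\begin{equation}\label{struct}
L^{-1}I\le\mathsf a\le LI,\qquad t\|Y(t)\|_\infty^2\le L,\qquad\int_0^T\|Y(t)\|_\infty^2dt\le L.
\end{equation}
Denote by $P_t\xi$ the solution of $\cP z=0$ with initial value $\xi$. For fixed $(x,t)$, the map $\xi\mapsto P_t\xi(x)$ is integration against a probability measure. Let $\cM$ be the Hardy--Littlewood maximal operator on $\Sn$.

\begin{lemm}\label{linear}
The following hold for $0<t\le T$, with $C=C(n,L)$.
\begin{enumerate}
\item[(a)] If $\xi\ge0$ and $t/2\le s\le t$, then $P_s\xi(x)\le CP_t\xi(x)$.
\item[(b)] If $z\ge0$ is a Lipschitz weak subsolution on $\Sn\times[t/2,t]$, then $z(x,t)$ is at most $C$ times the mean of $z$ over $B_{\sqrt t}(x)\times[t/2,t]$. Here measurable coefficients are allowed.
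\item[(c)] We have $(P_t\xi)^2\le C\cM(\xi^2)$ and $P_t\big(d(x,\cdot)^2\big)(x)\le Ct$. For Borel sets $E$,
\[
|E\cap B_{5\sqrt t}(x)|\le C|B_{\sqrt t}(x)|\big(P_t1_E(x)\big)^{1/2}.
\]
\end{enumerate}
\end{lemm}

\begin{proof}
Part (a) is Moser's Harnack inequality in a cylinder of radius comparable to $\sqrt{t-s}$, and (b) is his local maximum estimate. See \cite{AS} or \cite[Chapter VI]{Lie}. Only times in $[t/4,t]$ are involved, and there $|Y|\le Ct^{-1/2}$.

For (c), let $\cP^0$ and $P^0_t$ correspond to $Y=0$. The kernel of $P^0_t$ is bounded above and below by Gaussians $C^{\pm1}t^{-n/2}\exp(-C^{\mp1}d(x,y)^2/t)$ \cite{Ar,SC}. If $\cP z=0$, then
\[
\cP^0(z^2)=2zY\cdot Dz-2\mathsf a^{ij}D_izD_jz\le L|Y|^2z^2 .
\]
Hence $(P_t\xi)^2\le CP^0_t(\xi^2)$. In the same way $(P_t^0\xi)^2\le CP_t(\xi^2)$. The three assertions now follow from the Gaussian bounds.
\end{proof}

Until the proof of Theorem \ref{main}, we assume that $f$ is smooth and that
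\begin{equation}\label{data}
K^{-1}\le f\le K,\qquad|f(x)-f(y)|\le\omega(d(x,y)).
\end{equation}
Here $\omega$ is continuous, concave and nondecreasing on $[0,\pi]$, with $\omega(0)=0$ and $\omega(r)\ge r$. Every positive continuous function satisfies \eqref{data} for some $K$ and $\omega$. To \emph{mollify} a function on $\Sn$ means to average its rotations against a smooth probability density on $SO(n+1)$ concentrated near the identity. This preserves bounds and moduli of continuity.

A constant is \emph{universal} if it depends only on $n,k,K,\omega$, and $C,c$ denote positive universal constants. We let $v$ be the smooth admissible solution of \eqref{K}. By \eqref{c01}, $|v|\le C$.

\section{The $C^1$ a priori estimate}

In this section $1\le k\le n-1$, and $u$, $W$ refer to the solution $v$.

\begin{prop}\label{C1}
There is a universal constant $C$ such that $|Dv|\le C$.
\end{prop}

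Fix $0<\lambda\le\frac12\min\rho$. For a function $z>\log\lambda$ put $\beta_z=\arccos(\lambda e^{-z})$. A computation gives
\begin{equation}\label{beta}
\lambda^2u[z]^{-2}=\cos^2\beta_z+|D\beta_z|^2\sin^2\beta_z .
\end{equation}
So $u[z]\ge\lambda$ exactly where $|D\beta_z|\le1$. Define $\theta$ by
\[
\beta_\theta(x)=\max_y\big(\beta_v(y)-d(x,y)\big).
\]
Thus $\beta_\theta$ is the least $1$-Lipschitz majorant of $\beta_v$. We have $v\le\theta\le\max v$ and
\begin{equation}\label{theta}
u\ge\lambda\ \text{ on }\{\theta=v\},\qquad u[\theta]=\lambda\ \text{ a.e. on }\{\theta>v\}.
\end{equation}
Mollifying $\beta_\theta$, we obtain smooth functions $\theta_m$, $m\ge1$, with $|\theta_m-\theta|\le1/m$ and $u[\theta_m]\ge\lambda$. If $|Q|<\lambda$, then $\<X-Q,\nu\>>0$ on $\partial\Omega_{\theta_m}$, so $\Omega_{\theta_m}$ is star-shaped about $Q$. In the limit, $\Omega_\theta$ is star-shaped about every $Q$ with $|Q|\le\lambda$.

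\begin{lemm}\label{touch}
Let $z$ be smooth and admissible, and let $0\le s\le1$. If $\cK[z]\ge se^{m(\theta_m-z)}$, then $se^{m(\theta_m-z)}\le C$, with $C$ independent of $\lambda$, $m$ and $s$.
\end{lemm}

\begin{proof}
Let $l=\max(\theta-z)$ be attained at $x$. We may assume $l>0$. Then $z'=z+l$ touches $\theta$ from above at $x$, and
\[
se^{ml-1}\le\cK[z](x)\le\cK[z'](x).
\]
It therefore suffices to show that $\cK[z'](x)\le C$. Choose $y$ with $\beta_\theta(x)=\beta_v(y)-d(x,y)$. If $y=x$, then $z'$ touches $v$ from above at $x$, and $\cK[z'](x)\le f(x)$.

Suppose $y\ne x$. Then $0<d(x,y)<\pi/2$ and $|D\beta_v(y)|=1$, so $u(y)=\lambda$. Continue the great circle from $y$ through $x$ to the point $e$ at distance $\beta_v(y)$ from $y$. Its distance from $x$ is $\beta_\theta(x)$. Put $Q=\lambda e$, $P=e^{v(y)}y$ and $P'=e^{\theta(x)}x$. Since $\<P,e\>=\<P',e\>=\lambda$,
\[
P'=Q+r(P-Q),\qquad r=\Big(\frac{|P'|^2-\lambda^2}{|P|^2-\lambda^2}\Big)^{1/2}\in[c,1].
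\]
The body $Q+r(\Omega_v-Q)$ lies in $\Omega_\theta\subset\Omega_{z'}$, and it touches $\partial\Omega_{z'}$ at $P'$. Hence the curvatures $\kappa'$ of $\partial\Omega_{z'}$ at $P'$ satisfy
\[
\sigma_k(\kappa')\le r^{-k}\sigma_k(\kappa(P))\le Cu(y)=C\lambda .
\]
Moreover $\Omega_{z'}$ contains every segment from $P'$ to a point of the ball $\{|X|\le\lambda\}$. So $u[z'](x)\ge\lambda$, and \eqref{K} gives $\cK[z'](x)\le C$.
\end{proof}

We shall use the following observation twice. \emph{If smooth admissible functions $z_m$ are uniformly Lipschitz and converge uniformly, then $Dz_m$ converges in $L^2$.} Indeed, let $V_m=Dz_m/\sqrt{1+|Dz_m|^2}$. The functions $\dv V_m$ have mean zero, so they are bounded in $L^1$ by \eqref{meanconvex}. Thus $\int(V_m-V_l)\cdot D(z_m-z_l)\,dx\to0$, and this integral dominates a fixed multiple of $\|D(z_m-z_l)\|_{L^2}^2$.

Let $\tilde v_m$ be the solution of $\cK[\tilde v_m]=e^{m(\theta_m-\tilde v_m)}$ given by Lemma \ref{smooth}. By \eqref{c01}, these functions are bounded in $C^1$ independently of $m$. A subsequence converges uniformly and in $W^{1,2}$ to a Lipschitz function $\tilde v$. This is our envelope. By Lemma \ref{touch}, $\tilde v_m\ge\theta_m-C/m$, and so $\tilde v\ge\theta\ge v$. Set
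\[
U=\{\tilde v>v\}.
\]
By \eqref{theta}, $\{u<\lambda\}\subset U$.

\begin{lemm}\label{env}
We have $u[\tilde v]\ge\lambda$ almost everywhere. If $z\ge v$ is smooth and admissible and $u[z]\ge\lambda$, then $\tilde v\le z$.
\end{lemm}

\begin{proof}
On $\partial\Omega_{\tilde v_m}$ we have $\vp=m\theta_m-(m+n+1)\tilde v_m$. At a minimum point of $u[\tilde v_m]$, the identities \eqref{ids} give $\<X,\nabla\vp\>+k\ge0$. With $p=D\tilde v_m$, this says
\[
(m+n+1)|p|^2\le m\,p\cdot D\theta_m+k(1+|p|^2).
\]
Hence $|p|^2\le|D\theta_m|^2+2k/m$ at that point. Since $\tilde v_m\ge\theta_m-C/m$, we get $\min u[\tilde v_m]\ge(1-o(1))\lambda$. This proves the first assertion.

For the second, $\beta_z$ is a $1$-Lipschitz majorant of $\beta_v$, so $z\ge\theta\ge\theta_m-1/m$. Then \eqref{comp} gives $(m+n-k)(\tilde v_m-z)\le1-\min\log\cK[z]$. Let $m\to\infty$.
\end{proof}

The next lemma is the main point of this section. It says that the mean of $u$ over $U$ is at most $\lambda$.

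\begin{lemm}\label{arith}
If $\lambda$ is less than a universal constant, then $\int_U(u-\lambda)f\,dx\le0$.
\end{lemm}

\begin{proof}
Fix $\eta>0$ and put $\lambda'=e^{-\eta}\lambda$. For $0\le s\le e^{-m\eta}$, let $z_s$ solve
\[
\cK[z_s]=fe^{m(v-z_s)}+se^{m(\theta_m-z_s)} .
\]
By Lemma \ref{smooth}, $z_0=v$, and $z_s$ is smooth and nondecreasing in $s$. By Lemma \ref{touch}, $\cK[z_s]\le C$. Hence $\sigma_k(\kappa)\le C$ on $M_s=\partial\Omega_{z_s}$. Consider
\[
I(s)=\int_{M_s}(u[z_s]-\lambda')\sigma_k\,d\mu=\int_{\Sn}(u[z_s]-\lambda')\cK[z_s]\,dx .
\]
Let $V\ge0$ be the outward normal speed of $M_s$. We use Minkowski's formula $k\int u\sigma_k\,d\mu=(n-k+1)\int\sigma_{k-1}\,d\mu$ and the variation formula $\frac d{ds}\int\sigma_j\,d\mu=(j+1)\int\sigma_{j+1}V\,d\mu$ \cite{R}. They give
\[
I'(s)=\int_{M_s}\big[(n-k+1)\sigma_k-(k+1)\lambda'\sigma_{k+1}\big]V\,d\mu .
\]
By \eqref{mac}, $\sigma_{k+1}\le C\sigma_k$ on $M_s$. So $I'\ge0$ if $\lambda$ is universally small.

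Let $\hat v_m$ be $z_s$ at $s=e^{-m\eta}$. Put $\chi_m=e^{m(v-\hat v_m)}\le1$ and $\chi_m'=e^{m(\theta_m-\eta-\hat v_m)}\le C$. We have shown that
\begin{equation}\label{Im}
\int(u-\lambda')f\,dx\le\int(u[\hat v_m]-\lambda')(f\chi_m+\chi_m')\,dx .
\end{equation}
By \eqref{c01}, the $\hat v_m$ are bounded in $C^1$ independently of $m$. Along a further subsequence, $\hat v_m\to\hat v$ uniformly and in $W^{1,2}$, while $\chi_m\to\chi$ and $\chi'_m\to\chi'$ weakly$^*$ in $L^\infty$. We have $\hat v\ge v$, and \eqref{comp} gives $\hat v\ge\tilde v-\eta\ge\theta-\eta$.

The function $\chi$ vanishes off $\{\hat v=v\}$, and on that set $u[\hat v]=u$ a.e. The function $\chi'$ vanishes off $\{\hat v=\theta-\eta\}$. On that set $\theta>v$, so $u[\hat v]=e^{-\eta}u[\theta]=\lambda'$ a.e. there, by \eqref{theta}. The limit of \eqref{Im} is therefore
\[
\int(1-\chi)(u-\lambda')f\,dx\le0 .
\]
Off $U$ the integrand is nonnegative. Hence $\int_U(1-\chi)(u-\lambda)f\,dx\le0$. Finally $0\le\chi\le1$, and $\chi=0$ a.e. on $\{\tilde v>v+\eta\}$. Letting $\eta\to0$ proves the lemma.
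\end{proof}

On the other hand, mean convexity forces the harmonic mean of $u$ over $U$ to be at least $\lambda$, up to a small error. Together the two inequalities give the following decay.

\begin{lemm}\label{holder}
We have $\|Dv\|_{L^{4n}}\le C$. Consequently $|v(x)-v(y)|\le Cd(x,y)^{3/4}$.
\end{lemm}

\begin{proof}
Let $0<\delta<1$. Mollify $f$ to obtain $\bar f$ with $|\log(\bar f/f)|\le\delta$ and $|D\bar f|\le C_\delta$. Here $C_\delta$, like $c_\delta$ and $\lambda_\delta$ below, depends only on $n,k,K,\omega,\delta$. Let $\cK[\bar v]=\bar f$ and $z=\bar v+\delta$. By Lemma \ref{smooth}, $v\le z\le v+2\delta$ and $u[z]\ge c_\delta$. If $\lambda\le c_\delta$, Lemma \ref{env} shows that $\xi=\tilde v-v$ satisfies $0\le\xi\le2\delta$.

Let $\tilde W=\sqrt{1+|D\tilde v|^2}$. By convexity, $\tilde W-W\ge Dv\cdot D\xi/W$. Off $U$ we have $\xi=0$, and $D\xi=0$ a.e. So \eqref{meanconvex} gives
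\[
\int_U\bar fe^{-v}(\tilde W-W)\,dx\ge-\int_{\Sn}\xi\dv\Big(\bar fe^{-v}\frac{Dv}W\Big)dx\ge-C\delta(1+C_\delta)|U| .
\]
Here $e^{-v}W=1/u$ and $e^{-v}\tilde W=e^\xi/u[\tilde v]\le e^{2\delta}/\lambda$. Multiplying by $\lambda$, we find for all $\lambda$ below some $\lambda_\delta>0$ that
\[
\int_U\Big(\frac\lambda u-1\Big)f\,dx\le C\delta|U|.
\]
Adding the inequality of Lemma \ref{arith}, divided by $\lambda$, we obtain
\[
\int_U\Big(\frac\lambda u+\frac u\lambda-2\Big)f\,dx\le C\delta|U| .
\]
The bracket is nonnegative, and it is at least $1/2$ unless $\lambda/2<u<2\lambda$. So the part of $U$ where this double inequality fails has measure at most $C\delta|U|$. For small $\delta$ it follows that $|U|\le2|\{u<2\lambda\}|$. Since $\{u<\lambda\}\subset U$, we conclude that
\[
|\{u<\lambda/2\}|\le C\delta\,|\{u<2\lambda\}|\qquad\text{for }\lambda\le\lambda_\delta .
\]
Fix a universal $\delta$ with $C\delta\le4^{-4n-1}$. Iteration gives $|\{u<\lambda\}|\le C\lambda^{4n+1}$. Thus $W=\rho/u$ is bounded in $L^{4n}$, and Morrey's inequality completes the proof.
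\end{proof}

\noindent{\bf Proof of Proposition \ref{C1}.}
For small $d_0>0$ let $\zeta(d)=\sqrt{2(d+d_0)}-\sqrt{2d_0}$. Then $\zeta''=-\zeta'^3$, $\zeta'\ge(4d_0)^{-1/2}$ on $[0,d_0]$, and $\zeta(d_0)=(2-\sqrt2)\sqrt{d_0}$. We claim that for a universal $d_0$,
\[
v(x)-v(y)\le\zeta(d(x,y))\qquad\text{whenever }d(x,y)\le d_0 .
\]
This gives $|Dv|\le\zeta'(0)$. By Lemma \ref{holder}, the inequality holds when $d(x,y)=d_0$, if $d_0$ is small. If the claim fails, then $v(x)-v(y)-\zeta(d(x,y))$ has a local maximum at a pair with $0<d(x,y)<d_0$.

Let $R$ be the reflection of $\Sn$ exchanging $x$ and $y$, and let $v^*=v\circ R$. Let $r$ be the signed distance from the equator fixed by $R$, positive at $x$, and let $e_n=Dr(x)$. Varying $x$ and $y$ separately, we find at $x$
\[
Dv=-Dv^*=\zeta'e_n,\qquad D_{nn}v^*\ge\zeta'^3 .
\]
The function $v-v^*-\zeta(2r)$ has a local maximum at $x$, and $D^2r(x)\le0$. Hence $D^2v-D^2v^*\le-4\zeta'^3e_n\otimes e_n$ at $x$. Write $S=S[v](x)$, $S^*=S[v^*](x)$ and $l=\zeta'^3/W^2$. For small $d_0$ we have $l\ge W/8\ge1$, and so
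\[
S\ge S^*+4l\,e_n\otimes e_n,\qquad S^*_{nn}\le1-l\le0 .
\]

Let $S'$ be the restriction of $S^*$ to $e_n^\perp$. Then $\sigma_{k-1}(S')\ge\sigma_{k-1}(S^*)$. This is trivial for $k=1$. For $k\ge2$, first average $S^*$ with its conjugate under $e_n\mapsto-e_n$, and then raise the last diagonal entry to $0$. By concavity and monotonicity, neither step decreases $\sigma_{k-1}$. Consequently
\[
\sigma_k(S)\ge\sigma_k(S^*)+4l\,\sigma_{k-1}(S')\ge cW\sigma_k(S^*)^{(k-1)/k}.
\]
By \eqref{K}, both $\sigma_k(S)$ and $\sigma_k(S^*)$ are comparable to $W^{k-1}$. Thus $W^{1/k}\le C$. Since $W\ge(4d_0)^{-1/2}$, this is impossible for small $d_0$. \qed

\section{The second order a priori estimates and the proof of main results}

Until the proof of Theorem \ref{main} we assume $2\le k\le n-1$. We now write $v_0$ for the solution of \eqref{K}, and $w_0$, $\vp_0$ for the associated functions. By Proposition \ref{C1} there is a universal $c_0$ with $2c_0\le u\le\rho\le1/(2c_0)$ for $v_0$. By \eqref{mac}, $w_0\ge c$. The function $\vp_0=\log f-(n+1)v_0$ is universally bounded and has modulus of continuity $C\omega$. Since $|A|\le H$, we have $|D^2v_0|\le Cw_0$. So our task is to estimate $w_0$.

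Set
\[
q=8c_0^{-4},\qquad\eta=\frac1{4(k+1)} .
\]
Three small parameters $\eps,\vt,T\in(0,1]$ will be chosen, in this order. For the time being $C$ and $c$ do not depend on them, while $C_\eps$ may depend on $\eps$. Choose $\tau>0$ with $\vt(2\tau)^{-\eta}\ge4\max w_0$. None of these constants will depend on $\tau$. Put
\[
\Lambda_0(t)=\vt\,T^{\eta-\frac12}t^{-\eta},\qquad\Lambda(t)=\Lambda_0(t+\tau)\le\Lambda_0(t).
\]
For $0<t\le T$,
\begin{equation}\label{Lam}
\int_0^t\Lambda_0^2\le2t\Lambda_0(t)^2\le2\vt^2(t/T)^{1/2},\qquad\int_0^t\Lambda_0\le2t\Lambda_0(t)\le2\vt\sqrt t .
\end{equation}
We deform $v_0$ by the parabolic equation
\begin{equation}\label{flow}
\partial_tv=-\psi,\qquad\psi=\Psi(w,t):=\int_0^w\Big(\eps+\frac s{\Lambda(t)}\Big)^qds,\qquad v(\cdot,0)=v_0 .
\end{equation}
We say that the flow is \emph{controlled} on a subinterval of $[0,T]$ containing $0$ if, on that interval, it is smooth and admissible and
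\[
c_0<u\le\rho<1/c_0,\qquad w<\Lambda(t).
\]
By short time existence, this holds on some such interval.

Write $\gamma=\Psi_w$ and $\varkappa=w\Psi_{ww}/\Psi_w=qw/(\eps\Lambda+w)$. The function $\Psi$ is nondecreasing in $t$, and $w\Psi_w\le(q+1)\Psi$ for all $w\ge0$. Along a controlled flow,
\begin{equation}\label{gam}
\eps^q\le\gamma\le2^q,\qquad\eps^qw\le\psi\le2^qw,\qquad cw\le|A|\le Cw,\qquad|b|\le c_0^{-2}|A| .
\end{equation}
Introduce the linear operator
\[
\cP\xi=\partial_t\xi-\dv_g(\gamma\nabla\xi)-\gamma\<2b-wX,\nabla\xi\>
\]
and its solution operator $P_t$. Equation \eqref{wt} becomes $\cP w=2\psi w$.

\begin{lemm}\label{elem}
Let $\vt$ be less than a universal constant. Along a controlled flow,
\begin{gather}
c\le P_tw_0\le w\le(1+\sqrt t)P_tw_0,\label{wP}\\
0\le v_0-v\le Ct\Lambda_0(t),\qquad|Dv-Dv_0|\le C\sqrt t\,\Lambda_0(t),\qquad|D^2v|\le C\Lambda(t),\label{close}
\end{gather}
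and $\frac32c_0\le u\le\rho\le\frac2{3c_0}$. Moreover $\cP$ satisfies \eqref{struct} with $L=C_\eps$, and its drift satisfies $|Y|\le C\Lambda$.
\end{lemm}

\begin{proof}
We have $0\le\cP w\le C\Lambda w$. So \eqref{wP} follows from \eqref{Lam} and the maximum principle. The first and third bounds in \eqref{close} follow from \eqref{gam} and $w\ge c$.

Next apply the interpolation inequality $\|D\xi\|_\infty^2\le4\|\xi\|_\infty\|D^2\xi\|_\infty$ to $\xi=v(\cdot,s)-v(\cdot,s/2)$. It gives $\|D\xi\|_\infty\le C\sqrt s\,\Lambda_0(s)$. Summing over $s=2^{-j}t$ gives the second bound. In particular $\|v-v_0\|_{C^1}\le C\vt$, which yields the bounds for $u$ and $\rho$.

Finally, $d\mu=\rho^{n+1}u^{-1}dx$, so that
\[
\dv_g(\gamma\nabla\xi)=D_i(\gamma g^{ij}D_j\xi)+\gamma\<(n+1)\nabla v-b,\nabla\xi\>.
\]
Hence $\mathsf a^{ij}=\gamma g^{ij}$ and $|Y|\le C(1+w)\le C\Lambda$. Now use \eqref{Lam}.
\end{proof}

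We measure the oscillation of $w_0$ near $x$, at the scale $\sqrt t$, by
\[
\cD(x,t)=P_t\bigg[\Big(\sqrt{w_0(\cdot)/w(x,t)}-1\Big)^2\bigg](x).
\]
Both second order estimates come from the following inequality.

\begin{prop}\label{key}
There is a universal $N$ such that, along a controlled flow,
\begin{equation}\label{keyineq}
\tfrac12\cD+\eps^qtw^2\le N(\vp-\vp_0)+C\eps^{q+2}\vt^2(t/T)^{1/2}+C_\eps\,\omega(\sqrt t).
\end{equation}
\end{prop}

\begin{proof}
Since $\log(\sigma_k/\sigma_1)$ is increasing, $HF^{ij}\ge\delta_{ij}$. By \eqref{phit},
\[
\partial_t\vp\ge\cL\psi=\gamma\big(\cL w+\varkappa HF^{ij}a_ia_j\big)\ge\gamma\big(\cL w+\varkappa|a|^2\big).
\]
Using Proposition \ref{basic} and $\nabla\gamma=\gamma\varkappa a$, we obtain
\[
\cP\vp\ge\gamma\Big[(1+\varkappa)|a|^2+2\<a,b\>+|A|^2-(k-1)w-\<\varkappa a+2b,\nabla\vp\>\Big].
\]

The convexity of $\Psi$ is there to absorb the term $2\<a,b\>$. Where $w\ge\eps\Lambda$ we have $\varkappa\ge q/2$, and the choice of $q$ gives
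\[
2|a||b|\le\varkappa|a|^2+\tfrac14|A|^2 .
\]
Where $w<\eps\Lambda$ we have $\gamma\le(2\eps)^q$ and $|b|\le C\eps\Lambda$, so that
\[
2\gamma|a||b|\le\tfrac14\gamma|a|^2+C\eps^{q+2}\Lambda^2 .
\]
In both cases $|\<\varkappa a+2b,\nabla\vp\>|\le\frac14(|a|^2+|A|^2)+C|\nabla\vp|^2$. Therefore
\begin{equation}\label{Pphi}
\cP\vp\ge\tfrac12\gamma(|a|^2+|A|^2)-C\gamma|\nabla\vp|^2-C(\eps^{q+2}\Lambda^2+\Lambda).
\end{equation}

Let $\zeta=\frac12\log w+\eps^qtw^2$. By \eqref{Lam}, $tw^2\le1$. From $\cP w=2\psi w$ we get $\cP\log w=\gamma|a|^2+2\psi$ and $\cP(tw^2)\le w^2+4\psi$. Since $\eps^qw^2\le C\gamma|A|^2$, it follows that
\[
\cP\zeta\le C\gamma(|a|^2+|A|^2)+C\Lambda,\qquad|\nabla\zeta|\le3|a| .
\]
Put $Z=e^{\zeta-N\vp}$, with $N\ge1$. We have $|\nabla\log Z|^2\ge\frac12N^2|\nabla\vp|^2-9|a|^2$. With \eqref{Pphi}, this gives
\begin{align*}
\frac{\cP Z}Z&=\cP\zeta-N\cP\vp-\gamma|\nabla\log Z|^2\\
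&\le\Big(C-\frac N2\Big)\gamma(|a|^2+|A|^2)+\Big(CN-\frac{N^2}2\Big)\gamma|\nabla\vp|^2+CN(\eps^{q+2}\Lambda^2+\Lambda).
\end{align*}
Fix a universal $N$ for which the first two terms are nonpositive. By \eqref{Lam} and the maximum principle,
\[
Z\le e^{E(t)}P_t\big(\sqrt{w_0}\,e^{-N\vp_0}\big),\qquad E(t)=C\eps^{q+2}\vt^2(t/T)^{1/2}+C\sqrt t .
\]

Since $\omega$ is concave,
\[
e^{N(\vp_0(x)-\vp_0(y))}\le1+C\omega(\sqrt t)\big(1+d(x,y)/\sqrt t\big).
\]
We insert this bound and use the Cauchy--Schwarz inequality, Lemma \ref{linear}(c) and $P_tw_0\le w$. The result is
\[
\exp\big(\eps^qtw^2-N(\vp-\vp_0)-E(t)\big)\le\frac{P_t\sqrt{w_0}}{\sqrt w}+C_\eps\omega(\sqrt t).
\]
Expanding the square in $\cD$ and using $P_tw_0\le w$ again, we get $P_t\sqrt{w_0}/\sqrt w\le1-\frac12\cD$. Now \eqref{keyineq} follows from $e^s\ge1+s$ and $\sqrt t\le\omega(\sqrt t)$.
\end{proof}

At a point where $v(\cdot,t)$ plus a constant touches $v_0$ from above, the right side of \eqref{keyineq} is small. This leads to a comparison principle in the time variable. Put
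\[
\delta(t)=\vt\,(t/T)^{1/4}+\omega(\sqrt t)^{1/2}.
\]

\begin{lemm}\label{compare}
There are a universal $C_1$, a constant $C_2$ depending also on $\eps$, and $T_1>0$ depending also on $\eps$ and $\vt$, with the following property. Let $T\le T_1$, and let the flow be controlled on $[0,T]$. Let $\ell>0$ be continuous and integrable on $(0,T]$, with
\begin{equation}\label{ell}
\ell(T)\ge C_1\eps\Lambda_0(T),\qquad\frac2t\int_{t/2}^t\ell(s)\,ds>\big(1+C_2\delta(t)\big)\ell(t)\quad(0<t<T).
\end{equation}
Then $v_0(x)-v(x,t)\le\int_0^t\ell(s)\,ds$ on $\Sn\times[0,T]$.
\end{lemm}

\begin{proof}
Otherwise $v_0(x)-v(x,t)-\int_0^t\ell$ has a positive maximum at some $(x,t)$ with $t>0$. At this point $Dv=Dv_0$ and $S[v]\le S[v_0]$. Since
\[
\vp=\log\sigma_k(S[v])+(1-k)\log W-(k+1)v,
\]
we get $\vp-\vp_0\le(k+1)(v_0-v)\le C\sqrt t$. So \eqref{keyineq} gives, at $(x,t)$,
\begin{equation}\label{attouch}
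\tfrac12\cD+\eps^qtw^2\le C\eps^{q+2}\vt^2(t/T)^{1/2}+C_\eps\omega(\sqrt t).
\end{equation}

Suppose $t=T$. Choose $T_1$ so that $C_\eps\omega(\sqrt{T_1})\le\eps^{q+2}\vt^2$. Then \eqref{attouch} gives $w(x,T)\le C\eps\Lambda_0(T)$. Hence $\psi(x,T)<C_1\eps\Lambda_0(T)\le\ell(T)$ for a universal $C_1$. But maximality requires $\psi(x,T)\ge\ell(T)$.

Suppose $t<T$. Then maximality gives
\begin{equation}\label{maxt}
\psi(x,t)=\ell(t),\qquad\int_{t/2}^t\psi(x,s)\,ds\ge\int_{t/2}^t\ell(s)\,ds .
\end{equation}
Let $\bar w=w(x,t)$. By the Cauchy--Schwarz inequality and \eqref{attouch},
\[
P_t|w_0-\bar w|(x)\le2\bar w\sqrt{\cD(x,t)}\le C_\eps\delta(t)\bar w .
\]
For $t/2\le s\le t$, \eqref{wP} and Lemma \ref{linear}(a) now give
\[
w(x,s)\le(1+\sqrt t)\big(\bar w+P_s|w_0-\bar w|(x)\big)\le\big(1+C_\eps\delta(t)\big)\bar w .
\]
Recall that $\Psi$ is nondecreasing in time and that $w\Psi_w\le(q+1)\Psi$. Thus
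\[
\psi(x,s)\le\big(1+C_\eps\delta(t)\big)^{q+1}\psi(x,t)\le\big(1+C_2\delta(t)\big)\psi(x,t).
\]
Together with \eqref{maxt}, this contradicts \eqref{ell}.
\end{proof}

\begin{prop}\label{exist}
There are universal $\eps$, $\vt$ and $T\le T_1$ for which the flow is controlled on $[0,T]$.
\end{prop}

\begin{proof}
\emph{Step 1.} We choose $\eps$, $\vt$ and $T_0\le T_1$ so that, for $T\le T_0$, a flow controlled on $[0,T]$ satisfies $w\le\Lambda/2$ there.

For $t\le\tau$, and on any interval of control, \eqref{wP} and the choice of $\tau$ give
\begin{equation}\label{early}
w\le2\max w_0\le\Lambda(t)/2 .
\end{equation}

For later times, consider $\ell=C_1\eps\Lambda_0$. Its mean over $[t/2,t]$ equals $(1+c_\eta)\ell(t)$, where $c_\eta>0$ depends only on $\eta$. Given $\eps$, choose $\vt$ and then $T_0$ so small that $C_2(\vt+\omega(\sqrt{T_0})^{1/2})<c_\eta$. Then Lemma \ref{compare} gives
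\begin{equation}\label{intpsi}
\int_0^t\psi(y,s)\,ds\le2C_1\eps\,t\Lambda_0(t)\qquad\text{for all }y\in\Sn,\ t\le T .
\end{equation}

Fix $t\in[\tau,T]$. Then $\Lambda_0(t)\le2\Lambda(t)$, and $\Lambda(s)\le2\Lambda(t)$ for $s\in[t/2,t]$. On this time interval let
\[
z(\cdot,s)=\big(P_sw_0-\Lambda(t)/8\big)_+ .
\]
Where $z>0$ we have $w\ge\Lambda(s)/16$. Hence $\gamma\ge16^{-q}$ and $z\le w\le C\psi$ there. So $z$ is a weak subsolution of the operator obtained from $\cP$ by replacing $\mathsf a^{ij}$ with $\max(\gamma,16^{-q})g^{ij}$. This operator satisfies \eqref{struct} with $L$ independent of $\eps$. By Lemma \ref{linear}(b) and \eqref{intpsi},
\[
z(\cdot,t)\le C\eps\Lambda(t),
\]
with $C$ independent of $\eps$, $\vt$ and $T$. Fix $\eps$ with $C\eps\le1/8$, and then $\vt$ and $T_0$ as above. We get $w\le2P_tw_0\le\Lambda(t)/2$.

\emph{Step 2.} Suppose that the flow is controlled on $[0,t')$, where $t'\le T$, and that $w\le\Lambda/2$ there. We show that it extends smoothly beyond $t'$, and that the conditions defining control persist for a short time.

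By \eqref{close}, $v$ is bounded in $C^2$. Since $\partial_tv$ is bounded, $Dv$ is H\"older continuous in space and time. The De Giorgi--Nash theorem, applied to $\cP w=2\psi w$, shows that $w$ is H\"older continuous up to $t'$. We may write \eqref{flow} as
\[
\partial_tv=\frac\psi w\,e^{-2v}\Big[\Big(\delta_{ij}-\frac{D_ivD_jv}{W^2}\Big)D_{ij}v-n\Big].
\]
This is a linear uniformly parabolic equation with H\"older coefficients. Schauder theory \cite{Lie} and differentiation of \eqref{flow} bound all derivatives of $v$ up to $t'$. By \eqref{keyineq}, $\vp$ is bounded below, so $v(\cdot,t')$ is admissible. The remaining inequalities are strict at $t'$, by Lemma \ref{elem} and the assumption on $w$. Short time existence proves the assertion.

\emph{Step 3.} Keep $\eps,\vt,\tau$ fixed. Let $\mathcal T$ be the set of $T\in(0,T_0]$ for which the flow with parameter $T$ is controlled on $[0,T]$. By \eqref{early} and Step 2, $\mathcal T$ contains every $T\le\min(\tau,T_0)$. It is open, since smooth solutions depend continuously on the parameter.

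Let $T_j\in\mathcal T$ converge to $T>0$. Suppose that the flow with parameter $T$ is controlled on $[0,t')$, with $t'\le T$. On compact subintervals it is the limit of the flows with parameters $T_j$. By Step 1 it therefore satisfies $w\le\Lambda/2$ on $[0,t')$, and Step 2 applies. Taking $t'$ maximal shows that $T\in\mathcal T$. Hence $\mathcal T=(0,T_0]$, and we take $T=T_0$.
\end{proof}

From now on $\eps,\vt,T$ are these universal constants, and $C,c$ may depend on them.

\begin{prop}\label{C2}
If $\int_0^1\sqrt{\omega(r)}\,\frac{dr}r<\infty$, then $|D^2v_0|\le C$.
\end{prop}

\begin{proof}
Let
\[
\ell(t)=C_1\eps\Lambda_0(T)\exp\Big(8C_2\int_t^T\delta(s)\frac{ds}s\Big).
\]
By the hypothesis, $\ell\le C$. On $[t/2,t]$ we have $\delta\ge\delta(t)/2$, and therefore $\ell(s)\ge\big(1+4C_2\delta(t)\log(t/s)\big)\ell(t)$. The mean of $\log(t/s)$ over this interval is $1-\log2>1/4$. So \eqref{ell} holds, and Lemma \ref{compare} gives $v_0-v(\cdot,t)\le Ct$. Dividing by $t$ and letting $t\to0$, we get $\eps^qw_0\le\psi(\cdot,0)\le C$.
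\end{proof}

For a general modulus $\omega$, we replace the maximum principle by an integration over a contact set.

\begin{prop}\label{W2p}
For $2<p<\infty$ we have $\|D^2v_0\|_{L^p}\le C(n,k,p,K,\omega)$.
\end{prop}

\begin{proof}
For large $\lambda$ put
\[
\Phi(x)=\max_{0\le t\le T}\big(v_0(x)-v(x,t)-\lambda t\big)\ge0,\qquad U=\{\Phi>0\}.
\]
For $x\in U$ let $t(x)$ be the largest maximizing time. This is a Borel function. By \eqref{close}, $0<t(x)\le t_\lambda:=(C/\lambda)^{1/\eta}<T$. Hence $\psi(x,t(x))=\lambda$, and
\begin{equation}\label{wlam}
2^{-q}\lambda\le w(x,t(x))\le\eps^{-q}\lambda .
\end{equation}
By \eqref{gam}, \eqref{wP} and Lemma \ref{linear}(c),
\begin{equation}\label{incl}
\{w_0>\eps^{-q}\lambda\}\subset U\subset\{\cM(w_0^2)>c\lambda^2\}.
\end{equation}
Let $\varrho=\varrho(\lambda)=t_\lambda^{1/4}+\omega(\sqrt{t_\lambda})$, which decreases to $0$ as $\lambda\to\infty$.

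\emph{Step 1.} We claim that
\begin{equation}\label{intD}
\int_U\cD(x,t(x))\,dx\le C\varrho\,|U| .
\end{equation}
In this step $g$, $h$, $u$, $\rho$, $W$, $F^{ij}$ and $\nabla$ refer to $v_0$. The function $\Phi$ is semiconvex, being the maximum of a family bounded in $C^2$. So it is twice differentiable almost everywhere, and the singular part of its distributional Hessian is nonnegative. Off $U$ it attains its minimum, so its pointwise Hessian is nonnegative there. Since $\sigma_kF^{ij}$ is divergence free and $\sigma_k\,d\mu=f\,dx$, it follows that
\begin{equation}\label{divfree}
\int_UF^{ij}\nabla_{ij}\Phi\;f\,dx\le0 .
\end{equation}

Let $x\in U$ be a point of twice differentiability. Put $t=t(x)$ and $\xi=v_0-v(\cdot,t)$. Then $\nabla^2\Phi(x)\ge\nabla^2\xi(x)$. Extending $\xi$ homogeneously of degree $0$ and using the Gauss formula, we find
\[
u\nabla_{ij}\xi=\tilde h_{ij}-h_{ij}+\frac{Dv_0\cdot D\xi}{W^2}h_{ij},
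\]
where, in a round orthonormal frame,
\[
\tilde h_{ij}=u\big(\delta_{ij}+D_iv_0D_jv_0-D_{ij}v(\cdot,t)-D_iv_0D_j\xi-D_jv_0D_i\xi\big).
\]
By \eqref{close}, $|\xi|+|D\xi|\le Ct^{1/2-\eta}$ and $|D^2v(\cdot,t)|\le Ct^{-\eta}$. So, by \eqref{graph}, the eigenvalues $\tilde\kappa$ of $\tilde h$ with respect to $g$ differ by at most $Ct^{1/2-2\eta}$ from the principal curvatures $\kappa(t)$ of the flow at $(x,t)$.

We have $|\kappa(t)|\le Ct^{-\eta}$, and $\sigma_k(\kappa(t))\ge c$ by \eqref{keyineq}. Along the segment from $\kappa(t)$ to $\tilde\kappa$, the function $\sigma_k$ varies by at most $Ct^{1/2-(k+1)\eta}=Ct^{1/4}$. For large $\lambda$ it stays positive, and so $\tilde\kappa\in\Gamma_k$. The concavity of $\log\sigma_k$ and the identity $F^{ij}h_{ij}=k$ now give
\begin{align*}
uF^{ij}\nabla_{ij}\Phi&\ge\log\sigma_k(\tilde\kappa)-\log\sigma_k(\kappa(0))-C|D\xi|\\
&\ge\vp(x,t)-\vp_0(x)-Ct^{1/4}\ \ge\ \frac1{2N}\cD(x,t)-C\varrho .
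\end{align*}
The last inequality is Proposition \ref{key}. Multiplying by $f/u$ and using \eqref{divfree}, we obtain \eqref{intD}.

\emph{Step 2.} Let $G=\{x\in U:\cD(x,t(x))\le\sqrt\varrho\}$. By \eqref{intD}, $|U\setminus G|\le C\sqrt\varrho\,|U|$. Put
\[
E=\{w_0>4\eps^{-q}\lambda\}\subset U,\qquad E'=\{w_0<2^{-q-2}\lambda\}.
\]
Let $x\in G$ and $t=t(x)$. By \eqref{wlam} and the definition of $\cD$, we have $P_t1_{E\cup E'}(x)\le4\sqrt\varrho$. So Lemma \ref{linear}(c) gives
\[
|(E\cup E')\cap B_{5\sqrt t}(x)|\le C\varrho^{1/4}|B_{\sqrt t}(x)| .
\]
For large $\lambda$, at least half of $B_{\sqrt t}(x)$ therefore lies outside $E'$. By Vitali's lemma, there are disjoint balls $B_i$ among the $B_{\sqrt{t(x)}}(x)$, $x\in G$, whose fivefold enlargements cover $G$. Thus
\[
|E\cap G|\le C\varrho^{1/4}\sum_i|B_i|\le C\varrho^{1/4}|\Sn\setminus E'| .
\]
Combining this with \eqref{incl} and $w_0^2\le\cM(w_0^2)$, we obtain for all $\lambda$ above a universal constant
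\[
|\{w_0>4\eps^{-q}\lambda\}|\le C\varrho(\lambda)^{1/4}\,|\{\cM(w_0^2)>c\lambda^2\}| .
\]
Multiply by $\lambda^{p-1}$ and integrate over $\lambda\ge\lambda_0$. Since $\cM$ is bounded on $L^{p/2}$,
\[
\int w_0^p\,dx\le C_p\lambda_0^p+C_p\,\varrho(\lambda_0)^{1/4}\int w_0^p\,dx .
\]
The integral is finite because $v_0$ is smooth. Choosing $\lambda_0$ large completes the proof.
\end{proof}

We can now prove the results stated in the introduction.

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
\emph{Estimates for smooth $f$.} Let $v$ be the solution of \eqref{K}. If $k=1$, the equation is
\[
(\delta_{ij}-W^{-2}D_ivD_jv)D_{ij}v=n-fe^{(1-n)v}.
\]
By Proposition \ref{C1} it is uniformly elliptic, with bounded right side. The H\"older estimate for the gradient \cite[Theorem 13.6]{GT}, followed by the linear $L^p$ and Schauder estimates, gives both estimates of the theorem.

Let $k\ge2$. The estimate in (i) is Proposition \ref{W2p}. For (ii), take $\omega(r)=Lr^\alpha$ with $L=\pi+\|f\|_{C^\alpha}$. By Proposition \ref{C2}, $S[v]$ stays in a fixed compact set $\Sigma\subset\Gamma_k$. On $\Sigma$, the function $\sigma_k^{1/k}$ agrees with the infimum of its tangent planes at points of $\Sigma$. This infimum is a concave, uniformly elliptic operator on all symmetric matrices. Since $Dv$ is Lipschitz, the theorems of Evans--Krylov and Caffarelli \cite[Theorems 6.6 and 8.1]{CC} bound $v$ in $C^{2,\beta}$ for some $\beta\in(0,\alpha)$.

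To reach the exponent $\alpha$, work in a chart. For small $h$, the difference $v(\cdot+h)-v$ is $O(|h|)$. It solves a linear uniformly elliptic equation with $C^\beta$ coefficients, whose right side is $O(|h|^{\alpha-\beta})$ in $C^\beta$. By Schauder's estimate, its $C^{2,\beta}$ norm is locally $O(|h|^{\alpha-\beta})$. So the second differences of the Hessian of $v$ with step $h$ are $O(|h|^\alpha)$. As $\alpha<1$, this bounds $v$ in $C^{2,\alpha}$.

\emph{Existence.} Let $f$ be positive and continuous. Take mollifications $f_j\to f$, and let $v_j$ be the corresponding smooth solutions. The $f_j$ satisfy \eqref{data} with the same $K$ and $\omega$. By \eqref{comp} and the estimates above, $v_j$ converges to a function $v$ in $C^1$ and weakly in every $W^{2,p}$.

In a chart, $\cK[v_j]$ is a linear combination of minors of the Hessian of $v_j$, with coefficients continuous in $(x,v_j,Dv_j)$. These minors are weakly continuous on $W^{2,p}$ for $p>n$. Hence $\cK[v]=f$ a.e. Since $\overline\Gamma_k$ is closed and convex, $S[v]\in\overline\Gamma_k$ a.e., and then $f>0$ gives $S[v]\in\Gamma_k$ a.e. So $e^v$ is an admissible solution, and it satisfies the estimate in (i). If $f\in C^\alpha$, the $v_j$ are bounded in $C^{2,\alpha}$, and so is $v$. Conversely, $v\in C^{2,\alpha}$ implies $f=\cK[v]\in C^\alpha$.

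\emph{Uniqueness.} Let $e^z$ be any admissible solution, and let $x_0$ be a maximum point of $z-v_j$. By Bony's maximum principle \cite{Bo}, every set of full measure contains points $x_i\to x_0$ with $D^2(z-v_j)(x_i)\le o(1)I$. Since $z\in C^1$ and $Dz(x_0)=Dv_j(x_0)$, we get
\[
S[z](x_i)\ge S[v_j](x_0)-o(1)I .
\]
By \eqref{K}, $(n-k)(z-v_j)(x_0)\le\log(f/f_j)(x_0)$. At a minimum point the reverse inequalities hold; there we use $S[z](x_i)\in\Gamma_k$. Thus
\begin{equation}\label{stab}
(n-k)\|z-v_j\|_\infty\le\|\log(f/f_j)\|_\infty .
\end{equation}
Letting $j\to\infty$ gives $z=v$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{cvx}.}
Convex functions are locally Lipschitz, so \eqref{convex} implies that $f$ is Lipschitz. By Theorem \ref{main}, the solution is $C^{2,\alpha}$ for every $\alpha<1$. Define $f_j$ by mollifying $f^{-1/k}$. Then $f_j$ is smooth, it satisfies \eqref{convex}, and $f_j\to f$ uniformly. By Theorem B, the corresponding bodies $\Omega_{v_j}$ are convex. The proof of \eqref{stab} applies to these $f_j$, so $v_j\to\log\rho$ uniformly. Hence $\Omega_{\log\rho}$ is convex. \qed

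\begin{rema}\label{sharp}
{\rm For continuous $f$ the solution need not be $C^{1,1}$. Take a smooth unbounded curve $\mu(s)$ in $\Gamma_k\cap\{\sigma_k=\binom nk\}$ such that $\mu=(1,\dots,1)$ for $s\le0$ and $\mu,\mu',\mu''$ grow at most exponentially. In normal coordinates $y$ at a point of $\Sn$, put $s=\log\log\log(1/|y|)-s_0$. Let
\[
v=\frac12\sum_i\big(1-\mu_i(s)\big)y_i^2\quad\text{where }s>0,
\]
and $v=0$ elsewhere. Then $v\in W^{2,p}$ for all $p<\infty$, and
\[
S[v]=\operatorname{diag}\mu(s)+O\big(e^{Cs}/\log(1/|y|)\big)\quad\text{where }s>0 .
\]
For large $s_0$, the function $v$ is admissible, and $\cK[v]$ extends to a positive continuous function on $\Sn$. But $D^2v$ is unbounded.

For $k\ge2$, Proposition \ref{C2} gives a $C^{1,1}$ solution whenever $\sqrt\omega$ satisfies the Dini condition. We do not know whether the Dini condition on $\omega$ itself is enough.}
\end{rema}

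\end{document}
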